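# Invariant strictly pseudoconvex CR structures on homogeneous manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the locally homogeneous strictly pseudoconvex CR manifolds of codimension one in all dimensions, with no assumption on the transitive Lie algebra. Each of them is locally equivalent to one of the following:

a) a standard CR manifold over a homogeneous Kähler manifold;

b) a hypersurface $\operatorname{Im}z-F(u,u)\in S$, where $S$ is an affinely homogeneous convex hypersurface;

c) the boundary of a Grauert tube over a rank one symmetric space;

d) a bundle whose fiber bounds a tube around anti-de Sitter space. Here the Lie algebra is that of a bounded symmetric domain of rank at most two, or an extension of $\mathfrak{su}_{n,1}\oplus\mathbb R$ by a Heisenberg algebra.

## 1. Introduction

Let $M$ be a connected smooth manifold with an integrable CR structure of codimension one. It is *strictly pseudoconvex* if its Levi form is definite, and *spherical* if it is locally equivalent to the unit sphere. We call $M$ *locally homogeneous* if, at each point, the germs of infinitesimal CR automorphisms span the tangent space.

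É. Cartan [5] found all such manifolds of dimension three. Dimension five was completed almost ninety years later ([8], [9], [13], [15]), with the help of the classification of low-dimensional Lie algebras. In higher dimensions the classifications known to us need an extra hypothesis:

- Compact homogeneous manifolds were studied by Morimoto and Nagano [16], Rossi [20], and Azad, Huckleberry and Richthofer [3]. Alekseevsky and Spiro [2] classified the simply connected ones with Levi form of any signature. Fang [10] recently settled which Morimoto–Nagano spaces embed as hypersurfaces of Euclidean space.
- Burns and Shnider [4] treated the spherical case.
- The Sasakian case reduces to homogeneous Kähler manifolds, described by Dorfmeister and Nakajima [7]; see also [1].

This paper removes these hypotheses for strictly pseudoconvex structures. Four constructions appear in the answer.

**I. Standard manifolds.** Let $\varphi$ be a local Kähler potential of a homogeneous Kähler manifold $B$. The hypersurface $\operatorname{Im}w=\varphi(b)$ of $\mathbb C\times B$ is called *standard*, extending the terminology of [2].

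**II. Siegel tubes.** Let $S\subset\mathbb R^k$ be an immersed hypersurface with definite second fundamental form, and let $F:\mathbb C^m\times\mathbb C^m\to\mathbb C^k$ be a Hermitian map, $m\ge0$. Assume that:

- for $u\neq 0$, the vector $F(u,u)$ points strictly to the convex side of $S$;
- $S$ is an orbit of a group of affine maps, each of whose linear parts $a$ satisfies $aF(u,u)=F(bu,bu)$ for some $b\in GL_m(\mathbb C)$.

The associated *Siegel tube* is
$$\{(z,u)\in\mathbb C^k\times\mathbb C^m:\ \operatorname{Im}z-F(u,u)\in S\}.$$

**III. Grauert tubes.** Let $Y$ be a rank one Riemannian symmetric space, compact or not, with $\dim Y\geq 2$. Its tangent vectors of a fixed length form a strictly pseudoconvex hypersurface for the adapted complex structure ([12], [14]). In the non-compact case the length must be less than the maximal radius.

**IV. Anti-de Sitter bundles.** For $t>0$, consider the orbit of $SO_{k-1,2}$ through $(\cosh t,i\sinh t,0,\dots,0)$ in the quadric $z_1^2+z_2^2-z_3^2-\dots-z_{k+1}^2=1$. It bounds a tube around anti-de Sitter space. In §3.3 we attach to each algebra $\mathfrak g$ of the following table a family $M_t(\mathfrak g)$, $t>0$, of homogeneous CR manifolds, locally fibered by these orbits.

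| n° | $\mathfrak g$ | $k$ |
|---|---|---|
| 1 | $\mathfrak{su}_{n,1}$, $n\ge1$ | 2 |
| 2 | $\mathfrak{su}_{n,1}\oplus\mathfrak{su}_{n',1}$, $n,n'\ge1$ | 3 |
| 3 | $\mathfrak{so}_{k-1,2}$, $k\ge4$ | $k$ |
| 4 | $\mathfrak{su}_{n,2}$, $n\ge3$ | 5 |
| 5 | $\mathfrak{so}^*_{10}$ | 7 |
| 6 | $\mathfrak e_{6(-14)}$ | 9 |
| 7 | $(\mathfrak{su}_{n,1}\oplus\mathbb R)\ltimes\mathfrak{heis}(V)$, $n\geq 1$ | $3+\dim V_1$ |

In n° 7, $V$ is an admissible symplectic module (Definition 3.2). Rows 1, 2, 4, 5 and 6 are non-compact forms of the five fibrations in [2, Theorem 1.5]. Row 7 has no compact analogue, and its algebras are neither amenable nor unimodular.

**Theorem 1.1.** *Every locally homogeneous strictly pseudoconvex CR manifold is locally equivalent to a manifold of type I, II, III or IV. Conversely, all manifolds of these four types are locally homogeneous and strictly pseudoconvex.*

**Corollary 1.2.** *In each dimension, apart from the standard manifolds and the Siegel tubes, there are only finitely many one-parameter families of locally homogeneous strictly pseudoconvex CR manifolds, up to local equivalence.*

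Types I and II are given in terms of Kähler geometry and real affine geometry. We do not enumerate the hypersurfaces $S$, and the four types may overlap. In dimension five, types III and IV consist of three families, attached to $S^3$, $H^3$ and $\mathfrak{so}_{2,2}$, in agreement with [15].

The paper is organized as follows. In §2 we fix notation and state the results that we quote. The models are constructed in §3.

In §4 we move the CR structure by the Reeb flow at imaginary times, as Lempert and Szőke [14] do with the geodesic flow. If $M$ is not standard, the Levi form degenerates in finite time. At that moment the isotropy algebra grows, and it acts on the normal space of a singular orbit with a strictly convex hypersurface orbit. This convexity replaces the root system arguments of the compact case.

The three resulting cases are treated in §5, §6 and §7, and the proofs are assembled in §8.

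## 2. Basic facts about homogeneous CR structures

### 2.1 The CR algebra

A spherical manifold is of type I, so from now on $M$ is not spherical. Its Chern–Moser tensor [6], or Cartan's tensor in dimension three, then vanishes nowhere. Normalizing the length of this tensor selects a contact form which is preserved by all infinitesimal automorphisms.

Fix $o\in M$ and let $\mathfrak g$ be the Lie algebra of germs at $o$ of all infinitesimal automorphisms. They are Killing fields of the Webster metric. So $\mathfrak g$ is finite-dimensional, and the isotropy algebra $\mathfrak l$ is compactly embedded and contains no non-zero ideal of $\mathfrak g$.

The contact form gives $\theta\in\mathfrak g^*$, and the preimage of $T^{01}_oM$ is a subalgebra $\mathfrak q\subset\mathfrak g^{\mathbb C}$. We have
$$\mathfrak q\cap\bar{\mathfrak q}=\mathfrak l^{\mathbb C},\qquad \mathfrak q+\bar{\mathfrak q}=(\ker\theta)^{\mathbb C}.$$
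Near $o$, the manifold $M$ is the $G$-orbit of the base point in the local quotient $G^{\mathbb C}/Q$ (see [11]).

A derivation of $\mathfrak g$ which preserves $\mathfrak q$ generates local automorphisms of $M$ fixing $o$. Hence
$$\text{every derivation of }\mathfrak g\text{ preserving }\mathfrak q\text{ lies in }\operatorname{ad}\mathfrak l. \tag{2.1}$$
In particular, the group $L$ generated by $\operatorname{ad}\mathfrak l$ is compact.

Put $\omega(x,y)=\theta([x,y])$. Its kernel is $\mathfrak l+\mathbb RZ$, where $\theta(Z)=1$ and $[Z,\mathfrak l]=0$. We call $Z$ a *Reeb element* and put $A=\operatorname{ad}Z$.

The space $\mathfrak m=\ker\theta/\mathfrak l$ is symplectic, and $\Lambda=\mathfrak q/\mathfrak l^{\mathbb C}$ is Lagrangian in $\mathfrak m^{\mathbb C}$. We choose the sign of $\theta$ so that $\Lambda$ is *positive*, that is, $i\omega(v,\bar v)>0$ for $0\neq v\in\Lambda$. Note that
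$$i\omega\big(e^{itA}v,\overline{e^{itA}w}\big)=i\omega(v,e^{-2itA}\bar w),\qquad t\in\mathbb R. \tag{2.2}$$
An ideal on which $\theta$ vanishes lies in $\mathfrak l$, so it is zero.

**Lemma 2.1.** *If $[Z,\mathfrak q]\subset\mathfrak q$, then $M$ is of type I. Otherwise $\mathfrak g$ has trivial center and $\mathfrak q$ is its own normalizer in $\mathfrak g^{\mathbb C}$.*

*Proof.* In the first case $\mathfrak q+\mathbb CZ$ and $\omega$ define an invariant Kähler structure on the quotient of $G$ by the connected stabilizer of $\theta$. Then $M$ is standard over this quotient.

Suppose that $y\notin\mathfrak q$ normalizes $\mathfrak q$. Since $\mathfrak g+\mathfrak q$ has real codimension one in $\mathfrak g^{\mathbb C}$, a complex multiple of $y$ is congruent modulo $\mathfrak q$ to some $y_0\in\mathfrak g\setminus\mathfrak l$. This element normalizes $\mathfrak q$, hence also $\ker\theta$. So $y_0\in\mathfrak l+\mathbb RZ$, and $Z$ normalizes $\mathfrak q$. The same argument applies to a non-zero central element. ∎

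**From now on we assume that $[Z,\mathfrak q]\not\subset\mathfrak q$.** We identify $\mathfrak g$ with $\operatorname{ad}\mathfrak g$, take for $G$ the adjoint group, and denote the nilradical by $\mathfrak n$.

### 2.2 Quoted results

We use the standard theory of real algebraic groups [18]. An element is *elliptic* or *hyperbolic* if it is semisimple with imaginary or real eigenvalues, respectively. Every connected real algebraic group is a product $K\cdot T$ of a maximal compact subgroup and a maximal triangular (split solvable) subgroup.

We also need the following theorems.

**(A)** [7] A homogeneous Kähler manifold fibers holomorphically and equivariantly over a homogeneous bounded domain. The fiber is the Kähler product of a flag manifold and a flat manifold $\mathbb C^m/\Gamma$.

**(B)** [17] Let $G/K_0$ be an almost effective homogeneous Kähler manifold with $K_0$ connected. If its Kähler form is $\theta([\cdot,\cdot])$ for some $\theta\in\mathfrak g^*$, it is biholomorphic to the product of a homogeneous bounded domain and a flag manifold.

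**(C)** [24], [19] A split solvable Kähler algebra is the semidirect sum of a $J$-invariant abelian ideal and a *normal $j$-algebra*, that is, a split solvable Kähler algebra with exact form.

A normal $j$-algebra $\mathfrak t$ has a maximal split torus with basis $H_1,\dots,H_r$ and commuting elements $e_i=\pm JH_i$ such that
$$[H_i,e_j]=\delta_{ij}e_j,\qquad H_i+ie_i\in\mathfrak t^{01}.$$
Put $\varepsilon_i(H_j)=\delta_{ij}/2$. The roots of $\mathfrak t$ are among $2\varepsilon_i$, $\varepsilon_i$ and $\varepsilon_j\pm\varepsilon_i$ $(i<j)$. The root space of $2\varepsilon_i$ is $\mathbb Re_i$, and every one-dimensional ideal is one of these lines.

In the Siegel realization the $H_i$ act linearly. The weights of this action are the roots $\varepsilon_i+\varepsilon_j$ $(i\le j)$, with their full multiplicities, and the roots $\varepsilon_i$.

**(D)** [22] An open orbit of a connected affine group which carries an invariant Riemannian metric of Hessian type is convex.

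**(E)** [23] Let a connected real algebraic group $\hat H\subset GL(N)$ be transitive on an open convex cone containing no line. Then a maximal triangular subgroup $T$ is simply transitive on the cone. The dual of its maximal split torus has a basis $\varepsilon_1,\dots,\varepsilon_r$ with the following properties:

- the weights on $N$ are among the $\varepsilon_i+\varepsilon_j$;
- the non-zero weights on $\hat{\mathfrak h}$ are among the $\varepsilon_i-\varepsilon_j$;
- the weight space of $2\varepsilon_i$ is a line $\mathbb Re_i$, and $\sum e_i$ lies in the cone;
- every open $T$-orbit in $N$ contains a point $\sum\pm e_i$.

If $r=2$, the cone is a Lorentz cone.

**(F)** (Wang and Tits; see [25, §8.12].) A homogeneous Riemannian manifold whose isotropy group is transitive on the unit sphere is Euclidean or a rank one symmetric space.

## 3. The models

### 3.1 Siegel tubes

The Levi form of a Siegel tube at $u=0$ is the direct sum of the second fundamental form of $S$ and the normal component of $F$. The tube is preserved by the maps $(z,u)\mapsto(az+ic,bu)$, where $y\mapsto ay+c$ preserves $S$. It is also preserved by
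$$(z,u)\mapsto\big(z+c+2iF(u,w)+iF(w,w),\,u+w\big),\qquad c\in\mathbb R^k,\ w\in\mathbb C^m. \tag{3.1}$$
So it is homogeneous and strictly pseudoconvex.

**Lemma 3.1.** *Let $I\subset\mathfrak u$ be ideals of $\mathfrak g$ with $[\mathfrak u,\mathfrak u]\subset I$ and $[\mathfrak u,I]=0$. Put $\mathfrak w=\mathfrak q\cap\mathfrak u^{\mathbb C}$. If $\mathfrak u^{\mathbb C}=I^{\mathbb C}\oplus\mathfrak w\oplus\bar{\mathfrak w}$ and $\mathfrak u^{\mathbb C}+\mathfrak q=\mathfrak g^{\mathbb C}$, then $M$ is of type II.*

*Proof.* We have $[\mathfrak w,\mathfrak w]\subset\mathfrak q\cap I^{\mathbb C}=0$. Locally $G^{\mathbb C}/Q=U^{\mathbb C}/\exp\mathfrak w$, with coordinates $(z,u)\in I^{\mathbb C}\times\bar{\mathfrak w}$. Define $F$ by $[\bar w,u]=2iF(u,w)$. Then $U$ acts by (3.1), and its orbits are the fibers of
$$\pi(z,u)=\operatorname{Im}z-F(u,u).$$

For $y\in I$, the element $\exp(iy)$ translates $\pi$ by $y$. Since $G$ normalizes $U$ and $I$, it acts on the orbit space $I$ by affine maps, with linear parts $\operatorname{Ad}g|_I$. Hence $M=\pi^{-1}(S)$ for an orbit $S$.

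Since $U^{\mathbb C}$ is transitive, $\operatorname{Ad}g(\mathfrak w)$ is $U^{\mathbb C}$-conjugate to $\mathfrak w$. So $\operatorname{Ad}g$ is complex linear on $\mathfrak u/I$, which gives the maps $b$. The convexity conditions express the strict pseudoconvexity of $M$. ∎

### 3.2 Lorentzian space forms

Let $\tilde{\mathfrak g}$ be the isometry algebra of the $k$-dimensional Minkowski, de Sitter or anti-de Sitter space, with isotropy $\tilde{\mathfrak h}=\mathfrak{so}_{k-1,1}$. Let $Z$ be a unit timelike transvection and $\theta$ the dual covector.

On $\tilde{\mathfrak h}/\mathfrak{so}_{k-1}$ we have $\omega(y,Ay)<0$, and $A^2=0,\,1,\,-1$ respectively. Thus the Hermitian form (2.2) on this space is $\omega(y,Ay')$ multiplied by
$$2t,\qquad \sin 2t,\qquad \sinh 2t, \tag{3.2}$$
respectively. In the first and third cases it is positive for all $t<0$.

### 3.3 The manifolds $M_t(\mathfrak g)$

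*Rows 1–6.* These are the algebras of the bounded symmetric domains of rank at most two. The Siegel realization gives a grading $\mathfrak g=\mathfrak g_{-2}+\dots+\mathfrak g_2$ by the eigenvalues of an element $x$. Its even part is
$$\mathfrak g_{ev}=\mathfrak{so}_{k-1,2}\oplus\mathfrak l_0,\qquad \mathfrak l_0\text{ compact}.$$
Choose $\tilde{\mathfrak h}\ni x$ and $Z\in\mathfrak g_2+\mathfrak g_{-2}$ as in §3.2. Put $\mathfrak h=\tilde{\mathfrak h}+\mathfrak l_0$, and extend $\theta$ by zero on $\mathfrak l_0+\mathfrak g_{odd}$.

Consider a simple ideal with non-zero odd part. The center of $\mathfrak l_0$ acts on its complexified odd part with two opposite weights. The two weight spaces are abelian and $\mathfrak g_{ev}$-invariant.

The form $i\omega(w,\bar w)$ is definite on each of them. In degree $1$ this holds because $\theta|_{\mathfrak g_2}$ is timelike and the Hermitian map of the Siegel domain takes values in the closed cone. The flow of $Z$ carries degree $1$ to degree $-1$.

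Let $W^{01}$ be the sum of the positive weight spaces. Then
$$W^{01}\text{ is the only positive }\mathfrak l_0\text{-invariant Lagrangian subspace of }\mathfrak g_{odd}^{\mathbb C}. \tag{3.3}$$

*Row 7.* Let $\mathfrak s=\mathfrak{su}_{n,1}$ be graded as in row 1, by the element $x_1$ of an $\mathfrak{sl}_2$-triple $(e_1,x_1,f_1)$. Take $\theta(e_1)=1=-\theta(f_1)$, and let $W^{01}_{\mathfrak s}$ be the subspace just defined. Here $\mathfrak l_0=\mathfrak u_{n-1}$.

**Definition 3.2.** A real symplectic $\mathfrak s$-module $(V,\varpi)$, possibly zero, is *admissible* if:

1. $V=V_{-1}+V_0+V_1$ under $x_1$, and $\varpi(v,f_1v)>0$ for $0\ne v\in V_1$;
2. $V_0^{\mathbb C}$ contains a positive $\mathfrak u_{n-1}$-invariant Lagrangian subspace $V_0^{01}$ which is annihilated by $W_{\mathfrak s}^{01}$.

By (1), the non-trivial constituents of $V^{\mathbb C}$ are exterior powers of the standard module, as in Satake's embeddings of the ball [21]. Trivial modules are admissible. So is $\mathbb C^{n,1}$, which arises from the stabilizer of an isotropic line in $\mathfrak{su}_{n+1,2}$.

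Put
$$\mathfrak g=(\mathfrak s\oplus\mathbb Rx_2)\ltimes(V+\mathbb Re_2),\qquad [v,v']=\varpi(v,v')e_2,$$
where $x_2$ acts by $1$ on $V$ and by $2$ on $e_2$. Grade $\mathfrak g$ by $x=x_1+x_2$. Extend $\theta$ by $\theta(e_2)=1$ and $\theta(V+\mathbb Rx_2)=0$, and put
$$Z=\tfrac12(e_1-f_1),\qquad \mathfrak h=\mathbb Rx+\mathfrak u_{n-1}+V_1+\mathbb R(e_1-e_2),\qquad W^{01}=W^{01}_{\mathfrak s}+V_0^{01}.$$
Dualizing (2) gives $[W^{01}_{\mathfrak s},V_{\pm1}]\subset V_0^{01}$. So $W^{01}$ is again abelian, positive and $\mathfrak g_{ev}$-invariant.

**Proposition 3.3.** *In all seven rows and for every $t>0$, the subalgebra $e^{-itA}(\mathfrak h^{\mathbb C}+W^{01})$ defines a homogeneous strictly pseudoconvex CR manifold, denoted by $M_t(\mathfrak g)$.*

*Proof.* This subalgebra is contained in $(\ker\theta)^{\mathbb C}$ and is Lagrangian modulo $\mathfrak l^{\mathbb C}$, where $\mathfrak l$ is the stabilizer of $\theta$ in $\mathfrak h$. Its odd part is $W^{01}$. It remains to check that the even part is positive.

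In rows 1–6 this is (3.2). In row 7 we evaluate (2.2) at time $-t$. On $V_1$ we get $\varpi(v,f_1v)\sinh t$. On the orthogonal plane spanned by $x$ and $e_1-e_2$ we get a matrix with diagonal entries $4\sinh2t$ and $\sinh2t$, and determinant $8(\cosh2t-1)$. Both forms are positive. ∎

## 4. The Reeb flow at imaginary times

### 4.1 The ends

Put $\mathfrak q_t=e^{itA}\mathfrak q$. It is a subalgebra of $(\ker\theta)^{\mathbb C}$, it contains $\mathfrak l^{\mathbb C}$, and it does not depend on the choice of $Z$. Let $(t_-,t_+)\ni0$ be the maximal interval on which $\mathfrak q_t/\mathfrak l^{\mathbb C}$ is positive. We call $t_-$ the *inner end* and $t_+$ the *outer end* when they are finite.

**Lemma 4.1.** *There is at least one end. If there is only one, then $\|e^{sA}\|=O(|s|)$ on $\mathfrak m$ as $s\to\pm\infty$.*

*Proof.* The positive Lagrangian subspaces form the unit ball, for the operator norm, in a space of symmetric matrices. We center this ball at $\Lambda$. The map $\zeta\mapsto e^{\zeta A}\Lambda$ is holomorphic and non-constant, and it sends the strip $t_-<\operatorname{Im}\zeta<t_+$ into the ball. By Liouville's theorem the strip is not $\mathbb C$.

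For $g\in Sp(\mathfrak m)$, the point $g\Lambda$ has norm $\tanh\log\|g\|$. If the strip is a half-plane, the Schwarz lemma gives $1-\tanh\log\|e^{sA}\|\ge cs^{-2}$ for large $|s|$. ∎

Fix an end $t_0$. The Hermitian form on $\Lambda_0=\mathfrak q_{t_0}/\mathfrak l^{\mathbb C}$ is non-negative and degenerate, with kernel $\Lambda_0\cap\bar\Lambda_0$. Put
$$\mathfrak h=\mathfrak q_{t_0}\cap\mathfrak g,\qquad \mathfrak d=(\mathfrak q_{t_0}+\bar{\mathfrak q}_{t_0})\cap\mathfrak g,\qquad E=\mathfrak h/\mathfrak l,\qquad W=\mathfrak d/\mathfrak h,\qquad N=\mathfrak g/\mathfrak d.$$
Then $E\ne0$ is isotropic and $\mathfrak d/\mathfrak l=E^\perp$. Hence $k:=\dim N=\dim E+1\ge2$.

**Lemma 4.2.** *The symmetric form $\tau(x,y)=\omega(x,Ay)$ on $E$ is positive definite at an inner end and negative definite at an outer end.*

*Proof.* The two cases are exchanged by $A\mapsto-A$, so consider an inner end. For small $t>0$, the form
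$$\eta_t(v,w)=i\omega(v,\bar w)+2t\,\omega(v,A\bar w)-2it^2\omega(v,A^2\bar w)-\tfrac43t^3\omega(v,A^3\bar w)+\cdots$$
is positive on $\Lambda_0$, by (2.2). So $\tau\ge0$ on $E$.

Let $x\in E$ with $\tau(x,x)=0$. Then $\eta_t(x,x)=O(t^3)$. The Cauchy–Schwarz inequality gives $\omega(Ax,\bar\Lambda_0)=0$, so $y=Ax$ lies in $E$. With $c=\tau(y,y)$ we have
$$\eta_t(x,x)=\tfrac43ct^3+O(t^4),\qquad \eta_t(y,y)=2ct+O(t^2),\qquad \eta_t(x,y)=2ict^2+O(t^3).$$
The same inequality now gives $4c^2\le\frac83c^2$, so $c=0$.

Thus the kernel of $\tau$ on $E$ is $A$-invariant, and it lies in every $\mathfrak q_t/\mathfrak l^{\mathbb C}$. A positive subspace contains no non-zero real vector, so this kernel is zero. ∎

### 4.2 The isotropy representation at an end

Let $H$ be the connected group generated by $\mathfrak h$. We regard $Z$ as a vector of $N$ and $\theta$ as a vector of $N^*$. By Lemma 4.2, the orbits
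$$S=H\cdot Z\subset N,\qquad \Sigma=H\cdot\theta\subset N^*$$
are hypersurfaces transverse to the rays, with isotropy algebra $\mathfrak l$. Moreover $T_ZS=\ker\theta$.

Let $f$ and $f^*$ be the local functions of degree one which equal $1$ on $S$ and $\Sigma$. For $x\in\mathfrak h$,
$$\operatorname{Hess}f(xZ,xZ)=\operatorname{Hess}f^*(x\theta,x\theta)=-\theta(x^2Z)=\tau(x,x). \tag{4.1}$$
So **$f$ and $f^*$ are convex at an inner end and concave at an outer end**, strictly so in the non-radial directions.

The space $W$ has an $H$-invariant complex structure, with $W^{01}=\mathfrak q_{t_0}/\mathfrak h^{\mathbb C}$. The Levi form $\mathcal L(w)=i[w,\bar w]\in N$ is $H$-equivariant, so
$$\theta'(\mathcal L(w))>0\qquad\text{for }\theta'\in\Sigma,\ \ 0\ne w\in W^{01}. \tag{4.2}$$

**Lemma 4.3.** *If $\mathfrak h$ is not algebraic, then $M$ is of type II.*

*Proof.* The algebraic hull of $\mathfrak h$ consists of derivations of $\mathfrak g$ preserving $\mathfrak q_{t_0}$. Since $N^*=\mathfrak h\theta+\mathbb R\theta$, the hull is the sum of $\mathfrak h$ and the stabilizer of the line $\mathbb R\theta$.

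An element of the hull which fixes $\theta$ preserves $\mathfrak l$ and fixes $Z$ modulo $\mathfrak l$. So it preserves $\mathfrak q$, and it lies in $\mathfrak l$ by (2.1). Hence, if $\mathfrak h$ is not algebraic, its hull contains a hyperbolic derivation $\delta$ with $\delta\theta=-2\theta$.

The flow of $\delta+2$ on $N^*$ preserves $\Sigma$ and fixes $\theta$. It therefore preserves the second fundamental form at $\theta$. Being hyperbolic, $\delta+2$ vanishes. So $\delta=2$ on $N$ and $\delta=0$ on $E$. Moreover $\delta=1$ on $W$ by (4.2), and $\delta=0$ on $\mathfrak l$, which contains no nilpotent elements.

Thus $\mathfrak g=\mathfrak g_0+\mathfrak g_1+\mathfrak g_2$ is graded, with $\mathfrak g_0=\mathfrak h$, and we may take $Z\in\mathfrak g_2$. Lemma 3.1 applies with $I=\mathfrak g_2$ and $\mathfrak u=\mathfrak g_1+\mathfrak g_2$. ∎

**From now on we assume that $\mathfrak h$ is algebraic at each end.** Then $S$ meets each ray at most once, and $f$ is defined on the open cone $\mathbb R_+S$.

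**Lemma 4.4.** *Suppose that, at an inner end, $f^2$ or $(f^*)^2$ is a quadratic form. Then $M$ is of type III or is the tube over a sphere. The hypothesis holds whenever $\mathfrak g$ is semisimple and there is an inner end.*

*Proof.* By (4.1) the form is positive definite. So $S$ and $\Sigma$ are spheres and $H$ is compact. Since $-\theta\in\Sigma$, (4.2) gives $W=0$, that is, $\mathfrak q_{t_0}=\mathfrak h^{\mathbb C}$.

By (F), the manifold $Y=G/H$ is Euclidean or symmetric of rank one. The manifold $G/L$ is locally its unit cotangent bundle, and $Z$ generates a geodesic. Now $M$ is the orbit in $Y^{\mathbb C}$ through the point of this geodesic with parameter $-it_0$. So it bounds a Grauert tube.

If $\mathfrak g$ is semisimple, the Killing dual of $\theta$ lies in $\mathfrak l+\mathbb RZ$ and is orthogonal to $\mathfrak l$. So it is not in $\mathfrak l$, and $\theta$ does not vanish on it. The dual Killing form therefore restricts to a non-zero multiple of $(f^*)^2$. ∎

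**Lemma 4.5.** *At an outer end, $\mathbb R_+S$ is a convex cone without lines. In the notation of (E) there are numbers $\sigma_1,\dots,\sigma_r>0$, with $r\ge2$, such that:*

1. *$\mathfrak a=\{\sum\sigma_i\varepsilon_i=0\}$ is a maximal split torus of $H$;*
2. *the weights of $\mathfrak a$ are among $\varepsilon_i+\varepsilon_j$ on $N$, among $\varepsilon_i$ on $W$, and among $0$ and $\varepsilon_i-\varepsilon_j$ on $\mathfrak h$;*
3. *$H=T_0\cdot L$ with $T_0$ triangular.*

*We may assume that $Z=\sum e_i$ in $N$. Then $\theta$ vanishes on the weight spaces $\varepsilon_i+\varepsilon_j$ with $i\neq j$.*

*Proof.* The Hessian of $-\log f$ is a Riemannian metric, invariant under $\mathbb R_+\times H$. So the cone is convex by (D). It contains no line, because a positive concave function is constant on lines.

Apply (E) to the image of $\mathbb R_+\times H$ in $GL(N)$. The kernel of $H$ on $N$ is compact. On the span of the $e_i$ we have $f(\sum v_ie_i)=\prod v_i^{\sigma_i}$, and $\sigma_i>0$ by the strict convexity of $-\log f$.

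Only the weights on $W$ remain to be found. If $w\in W^{01}$ has weight $\lambda$, then $\mathcal L(w)$ has weight $2\lambda$ and $\theta(\mathcal L(w))\ne0$. Hence $\lambda=\varepsilon_i$ on $\mathfrak a$ for some $i$. ∎

### 4.3 Algebraicity

**Lemma 4.6.** *At an inner end, let $\mathfrak g'$ be a subalgebra with $\mathfrak g'+\mathfrak l=\mathfrak g$. Then $\mathfrak g'=(\mathfrak h\cap\mathfrak g')+[\mathfrak g',\mathfrak g']$. At an outer end the same holds for $\mathfrak g'=\mathfrak g$.*

*Proof.* A functional which annihilates the right side gives a functional $\lambda$ on $\mathfrak g/\mathfrak h$. It is invariant under $\mathfrak h\cap\mathfrak g'$, and this algebra is transitive on $S$ and $\Sigma$ near $Z$ and $\theta$.

Suppose that $\lambda|_W\ne0$. At an outer end this is impossible, since no $\varepsilon_i$ vanishes on $\mathfrak a$. At an inner end, the function
$$\theta'\mapsto\min\{\theta'(\mathcal L(w)):\ w\in W^{01},\ \lambda(w)=1\}$$
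is positive, concave, invariant and of degree one. So it is a positive multiple of $f^*$, which contradicts (4.1).

Thus $\lambda\in N^*$. It is constant on $S$, hence proportional to $\theta$. Since $\theta$ is not invariant, $\lambda=0$. ∎

**Proposition 4.7.** *The algebras $\mathfrak g$ and $\mathfrak q_t$ are algebraic. The Reeb element can be chosen nilpotent, hyperbolic, or elliptic and generating a circle.*

*Proof.* We have $\mathfrak g=\mathfrak h+[\mathfrak g,\mathfrak g]$, and both summands are algebraic. By Lemma 2.1, $\mathfrak q_t$ is a normalizer, so it is algebraic.

The stabilizer $\mathfrak l+\mathbb RZ$ of $\theta$ contains the Jordan components of $Z$. A non-zero nilpotent or hyperbolic component is not in $\mathfrak l$, so a multiple of it is a Reeb element. If both vanish, the stabilizer is compact, and its center contains a circle on which $\theta\ne0$. ∎

By Lemma 4.1, a hyperbolic Reeb element forces two ends.

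## 5. Case of a nilpotent Reeb element

**Proposition 5.1.** *If $Z$ is nilpotent and there is only one end, then $M$ is of type II.*

*Proof.* **Step 1: reduction to a Kähler manifold.** By Lemma 4.1, $A^2=0$ on $\mathfrak m$. An element of $\mathfrak l\cap[Z,\mathfrak g]$ is a commutator with $Z$ which commutes with $Z$. So it is nilpotent (Jacobson's lemma), hence zero. Therefore $A^2=0$ on $\mathfrak g$, and $Z\in\mathfrak n$.

The subspace $A\mathfrak m$ is real and isotropic. Hence $\Lambda\cap(A\mathfrak m)^{\mathbb C}=0$ and, dually, $\Lambda+(\ker A)^{\mathbb C}=\mathfrak m^{\mathbb C}$. The form (2.2) equals $i\omega(v,\bar v)+2t\,\omega(v,A\bar v)$, and it is positive on $\Lambda$ for $t$ in a half-line. It follows that
$$v\mapsto\theta([v,[v,Z]])\quad\text{is semidefinite on }\mathfrak g. \tag{5.1}$$
The kernel of this form is the centralizer $\mathfrak c$ of $Z$.

Put $I=\mathbb RZ+[Z,\mathfrak g]\subset\mathfrak n$. It is an ideal of $\mathfrak c$, and it is abelian because $2[Av,Aw]=A^2[v,w]=0$. Its $\omega$-orthogonal space is $\mathfrak c$.

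The algebra $\mathfrak q\cap\mathfrak c^{\mathbb C}$ projects onto a positive Lagrangian subspace of $(\mathfrak c/(\mathfrak l+I))^{\mathbb C}$. So $B=C/(L\exp I)$ is a homogeneous Kähler manifold. Its Kähler form is exact, being the curvature of the principal $\mathbb R$-bundle $C/(L\exp[Z,\mathfrak g])\to B$.

**Step 2: $L$ is a maximal compact subgroup of $C$.** By (A) and exactness, $B$ fibers over a bounded domain with fibers $\mathbb C^m/\Gamma$. A maximal compact subgroup $K$ of $C$ fixes a point of the base. Let $\Phi$ be the fiber over that point and $\mathfrak c_\Phi$ its stabilizer.

The algebra $\mathfrak c_\Phi$ acts on the factor $\mathbb C\Gamma/\Gamma$ of $\Phi$ by translations. This gives a surjective homomorphism $\pi:\mathfrak c_\Phi\to\mathbb C\Gamma$.

Suppose that $\pi(y)=a\ne0$ for some $y\in\mathfrak k$. Choose $v\in\mathfrak c_\Phi$ with $\pi(v)=Ja$. After averaging over $K$, we have $[y,v]=0$. Then the Kähler form vanishes everywhere on the fields $y,v$. But at some point of $\Phi$ the field $y$ equals $a$, and there the form is non-zero on $y,v$.

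Hence $\pi(\mathfrak k)=0$. So $K$ fixes a point of $\Phi$, and it is conjugate to $L$.

**Step 3: $B$ is flat.** By Step 2, $\mathfrak c=\mathfrak l\oplus\mathfrak u$ with $\mathfrak u\supset I$ triangular, and $\mathfrak u/I$ is a split solvable Kähler algebra.

Suppose that it is not abelian. We work in the algebraic Lie algebra $\mathfrak u/[Z,\mathfrak g]$, where $Z$ is central and nilpotent. By (C) there are real elements $x,e$ with
$$[x,e]=e,\qquad \theta(e)=\omega(x,e)\ne0,$$
such that the image of $\mathfrak q\cap\mathfrak u^{\mathbb C}$ contains $x+ie+cZ$ for some $c\in\mathbb C$.

This image is algebraic. So it contains the semisimple part $x_s+ie$ of that element, where $x_s$ is the semisimple part of $x$. Since $\theta$ vanishes on $\mathfrak q$, we get $\theta(e)=0$, a contradiction. Thus $[\mathfrak u,\mathfrak u]\subset I$.

If $x\in\mathfrak u$ is hyperbolic, then $\mathfrak u$ is the sum of $I$ and the centralizer of $x$ in $\mathfrak u$. So $\omega(x,\mathfrak c)=0$. Then $x\in(\mathfrak l+I)\cap\mathfrak u=I$, and $x=0$. Hence $\mathfrak u$ is the unipotent radical of $\mathfrak c$.

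**Step 4: $I$ and $\mathfrak u$ are ideals of $\mathfrak g$.** The group $U$ acts on the affine space
$$\mathcal A=\{\nu\in\mathfrak n^*:\ \nu|_I=\theta|_I\}.$$
The annihilator in $\mathfrak n$ of $\mathfrak u\cdot\theta$ is $\mathfrak n\cap(\mathfrak l+I)=I$. So the orbit of $\theta|_{\mathfrak n}$ is open in $\mathcal A$. Orbits of unipotent groups are closed, so this orbit is all of $\mathcal A$.

Since $U$ fixes $Z$, (5.1) shows that the affine function $\nu\mapsto\nu([v,[v,Z]])$ has one sign on $\mathcal A$. It is therefore constant, which means that $[v,[v,Z]]\in I$. By polarization and the Jacobi identity, $I$ is an ideal.

Now $U$ fixes $Z$ and $\theta|_I$, and it preserves the definite form induced by (5.1) on $[Z,\mathfrak g]$. Being unipotent, it centralizes $I$. So $\mathfrak u$ is the unipotent radical of the centralizer of $I$, and is an ideal.

Finally, $\mathfrak q\cap\mathfrak c^{\mathbb C}=\mathfrak l^{\mathbb C}\oplus\mathfrak w$ with $\mathfrak w=\mathfrak q\cap\mathfrak u^{\mathbb C}$. So $\mathfrak u^{\mathbb C}=I^{\mathbb C}\oplus\mathfrak w\oplus\bar{\mathfrak w}$. Also
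$$\tfrac12\dim\mathfrak m+1=\dim I+\dim_{\mathbb C}\mathfrak w,$$
whence $\mathfrak u^{\mathbb C}+\mathfrak q=\mathfrak g^{\mathbb C}$. Lemma 3.1 applies. ∎

## 6. Case of an outer end

In this section $t_+$ is finite, and the notation of Lemma 4.5 refers to this end. We call it *Lorentzian* if $r=2$ and $\sigma_1=\sigma_2$.

### 6.1 Case when the end is not Lorentzian

**Proposition 6.1.** *If the outer end is not Lorentzian, then there is no inner end and $Z$ is nilpotent.*

*Proof.* Zero is not a weight of $\mathfrak a$ on $N$ or $W$. So the centralizer of $\mathfrak a$ lies in $\mathfrak h$, and $\mathfrak a$ is a maximal split torus of $G$.

**Step 1: $\mathfrak g=\mathfrak h+\mathfrak n$.** Suppose not. A $T_0$-invariant subspace of $N$ which contains all the $e_i$ equals $N$. Hence some $2\varepsilon_i$ or $\varepsilon_i$ is a weight of $\mathfrak g/(\mathfrak h+\mathfrak n)$, and so a restricted root of $\mathfrak g/\mathfrak n$. Say $i=1$.

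The corresponding reflection is $\mu\mapsto\mu-2\mu(x_1)\varepsilon_1$, where $x_1\in\mathfrak a$ and $\varepsilon_1(x_1)=1$. It permutes the weights of $\mathfrak g$, so $-2\varepsilon_1$ is a weight. Since all $\sigma_i$ are positive, Lemma 4.5 leaves two cases: $r=2$, or $r=3$ with the relation $2\varepsilon_1+\varepsilon_2+\varepsilon_3=0$.

If $r=2$, the torus is a line and the set of weights is symmetric. On a generator the weights are among
$$2\sigma_2,\quad -2\sigma_1,\quad \sigma_2-\sigma_1,\quad \pm(\sigma_1+\sigma_2),\quad \sigma_2,\quad -\sigma_1,\quad 0,$$
and the first two occur. Symmetry forces $\sigma_1=\sigma_2$, which is excluded.

If $r=3$, the only possible weights congruent to $2\varepsilon_2$ modulo $\mathbb R\varepsilon_1$ are $2\varepsilon_2$ and $\varepsilon_2-\varepsilon_3=2\varepsilon_2+2\varepsilon_1$. So $\varepsilon_2(x_1)\in\{0,-\frac12\}$, and likewise for $\varepsilon_3$. This contradicts $(\varepsilon_2+\varepsilon_3)(x_1)=-2$.

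It follows that $L$ is a maximal compact subgroup of $G$. In particular, $Z$ is not elliptic.

**Step 2: there is no inner end.** The algebra $\mathfrak g'=\mathfrak t_0+\mathfrak n$ is triangular and algebraic, and $\mathfrak g=\mathfrak g'\oplus\mathfrak l$. Its maximal torus $\mathfrak a$ is its own centralizer in $\mathfrak g'$.

Suppose that $t_-$ is finite. By Lemma 4.6, the algebraic subalgebra $\mathfrak q_{t_-}\cap\mathfrak g'$ contains a maximal torus of $\mathfrak g'$. So there is $\gamma\in G'$ such that $\operatorname{Ad}\gamma(\mathfrak q_{t_-})$ contains $\mathfrak a$.

This algebra is $G'^{\mathbb C}$-conjugate to $\mathfrak q_{t_+}$, since $Z\in\mathfrak g'+\mathfrak l$. Maximal tori of $\mathfrak q_{t_+}\cap\mathfrak g'^{\mathbb C}$ are conjugate. Hence the conjugating element can be taken in the normalizer of $\mathfrak a$, which is $\exp\mathfrak a^{\mathbb C}$. Thus
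$$\operatorname{Ad}\gamma(\mathfrak q_{t_-})=\mathfrak q_{t_+}.$$

So $H$ has in $N$ a hypersurface orbit of the kind that occurs at an inner end. At each of its points $v$, the conormal $\theta'$ with $\theta'(v)=1$ satisfies $\theta'(x^2v)\le0$ for all $x\in\mathfrak h$.

By (E), this orbit contains a point $v=\sum v_ie_i$ with all $v_i\ne0$. Normalize $\sum\sigma_i=1$. Since $\theta'$ annihilates $\mathfrak av$, we have $v_i\theta'(e_i)=\sigma_i$. For $0\ne x\in\mathfrak a$ this gives
$$\theta'(x^2v)=4\sum\sigma_i\varepsilon_i(x)^2>0,$$
a contradiction.

With only one end, $Z$ is not hyperbolic. So it is nilpotent. ∎

### 6.2 Case when the end is Lorentzian

Now $f^2$ is a Lorentzian quadratic form. Take $x\in\mathfrak a$ with $\varepsilon_1(x)=1=-\varepsilon_2(x)$. Its eigenvalues are among $0,\pm2$ on $\mathfrak h$ and $N$, and among $\pm1$ on $W$.

This gives a grading $\mathfrak g=\mathfrak g_{-2}+\dots+\mathfrak g_2$ with
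$$\mathfrak g_{odd}\cong W,\qquad \mathfrak g_{ev}/\mathfrak h=N,\qquad \mathfrak q_{t_+}=\mathfrak h^{\mathbb C}+W^{01}.$$
The form $\theta$ is supported in degrees $\pm2$, and $Z\in\mathfrak g_{ev}$.

The manifold $G_{ev}/H$ is a homogeneous Lorentzian manifold. Its isotropy group contains $T_0$, which is an Iwasawa subgroup of $SO_{k-1,1}$. A $T_0$-fixed vector of a finite-dimensional module has highest weight zero, so it is fixed by $\mathfrak{so}_{k-1,1}$. Hence the curvature is constant. For $k=2$ this is clear by homogeneity.

So $\mathfrak g_{ev}$ maps to one of the three algebras $\tilde{\mathfrak g}$ of §3.2, with compact kernel $\mathfrak l_0\subset\mathfrak l$. The Reeb flow on $G_{ev}/L$ is the timelike geodesic flow. Thus the even part of $\mathfrak q_t$ is described by (3.2), after rescaling and translating $t$.

Choose the sign of $x$ so that $\mathfrak t_0\subset\mathfrak g_0+\mathfrak g_2$. Counting dimensions gives
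$$\mathfrak g_2=\tilde{\mathfrak g}_2,\qquad \mathfrak g_{-2}\ne0.$$

If $\mathfrak g_{ev}$ maps onto a semisimple $\tilde{\mathfrak g}$, then $\mathfrak n\cap\mathfrak g_{ev}=0$. In that case $\theta(\mathfrak n)=0$, so $\mathfrak n=0$ and $\mathfrak g$ is semisimple.

**Proposition 6.2.** *In the de Sitter and Minkowski cases, $M$ is of type II or III.*

*Proof.* In the de Sitter case $\tilde{\mathfrak g}=\mathfrak{so}_{k,1}$ is generated by $\tilde{\mathfrak g}_2$ and any non-zero vector of $\tilde{\mathfrak g}_{-2}$. So $\mathfrak g$ is semisimple. By (3.2) there is an inner end, and Lemma 4.4 applies.

In the Minkowski case, suppose first that there is no inner end. By (3.2), the curve $e^{\zeta A}\Lambda$ is not periodic, so $Z$ is not elliptic. Hence it is nilpotent, and Proposition 5.1 applies.

Suppose now that there is an inner end. The even part of $\mathfrak q_t$ is still positive there, so the space $E$ of that end is odd. The parity automorphism of $\mathfrak g$ preserves the corresponding hypersurface $S$, fixes $Z$ and acts by $-1$ on $T_ZS$.

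So the tangential third derivatives of $f^2$ vanish at $Z$. Those involving the radial direction vanish because $f^2$ has degree two. By homogeneity $f^2$ is a quadratic form, and Lemma 4.4 applies. ∎

**Proposition 6.3.** *In the anti-de Sitter case, $M$ is of type IV.*

*Proof.* Here $\tilde{\mathfrak g}=\mathfrak{so}_{k-1,2}$. The spaces $\tilde{\mathfrak g}_{\pm2}$ are Minkowski spaces of dimension $k-1$, and $\theta|_{\mathfrak g_2}$ is timelike.

*Case (1): $\mathfrak g_{-2}$ contains a non-null vector $y$.* Then $[y,[y,\mathfrak g_2]]=\tilde{\mathfrak g}_{-2}$. So $\mathfrak g_{ev}=\tilde{\mathfrak g}\oplus\mathfrak l_0$ and $\mathfrak g$ is semisimple. No simple ideal lies in $\mathfrak g_0$, since $\theta(\mathfrak g_0)=0$.

A maximal split torus of $\tilde{\mathfrak g}$ containing $x$ is maximal in $\mathfrak g$. Let $2\eta_1,2\eta_2$ be the long restricted roots of $\tilde{\mathfrak g}$ with $\eta_i(x)=1$. For $k=2$ there is only $2\eta_1$. These roots have multiplicity one.

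A root $a\eta_1+b\eta_2$ of $\mathfrak g_{odd}$ satisfies $a+b=\pm1$. By reflection it also satisfies $a-b=\pm1$. So it equals $\pm\eta_i$.

Thus each simple ideal has restricted root system of type $C$ or $BC$, with long roots of multiplicity one, and the total rank is at most two. By the tables of real forms [18], $\mathfrak g$ is in one of rows 1–6, with the grading of §3.3. By (3.3), $W^{01}$ is the subspace defined there. Hence $M=M_t(\mathfrak g)$ with $t=t_+$.

*Case (2): $\mathfrak g_{-2}=\mathbb Rf_1$ is a null line.* The centralizer of $f_1$ in $\mathfrak g_2$ is a null line $\mathbb Re_2$. Let $\mathbb Re_1$ be the other null line in the plane spanned by $e_2$ and the vector dual to $\theta|_{\mathfrak g_2}$.

After scaling, $(e_1,x_1,f_1)$ is an $\mathfrak{sl}_2$-triple and $\theta(e_1)=\theta(e_2)=1=|\theta(f_1)|$. Put $x_2=x-x_1$, and write weights as pairs of eigenvalues of $(x_1,x_2)$.

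Since $\mathfrak g_0$ normalizes $\mathbb Rf_1$, the weights of $\mathfrak g_{ev}$ are among $(\pm2,0)$, $(0,0)$, $(\pm1,1)$ and $(0,2)$. The zero weight space is the sum of $\mathbb Rx_1+\mathbb Rx_2$ and a compact algebra. The form $\theta$ is supported on $e_1,f_1,e_2$.

We have $(\operatorname{ad}e_1)^2=0$ on $\mathfrak g_{odd}$. So the weights of $\mathfrak g_{odd}$ are among $(\pm1,0)$ and $(0,\pm1)$. A vector of weight $(0,-1)$ would lie in the kernel of $\omega$, so this weight does not occur.

Let $\mathfrak g^0$ and $V$ be the eigenspaces of $x_2$ for the eigenvalues $0$ and $1$. Then
$$\mathfrak g=\mathfrak g^0+V+\mathbb Re_2,$$
and the bracket $V\times V\to\mathbb Re_2$ is non-degenerate.

The unipotent radical of $\mathfrak g^0$ contains no vector of weight $(0,0)$ or $(\pm2,0)$. It contains none of weight $(\pm1,0)$ either, since such a vector has a bracket equal to $e_1$ or $f_1$. So $\mathfrak g^0$ is the direct sum of $\mathfrak s=\mathfrak{su}_{n,1}$, of $\mathbb Rx_2$ and of a compact ideal. This ideal lies in $\mathfrak l$, and discarding it leaves a transitive subalgebra.

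Now $\mathfrak h=\mathbb Rx+\mathfrak l+V_1+\mathbb R(e_1-e_2)$, with $\mathfrak u_{n-1}\subset\mathfrak l$. Concavity (4.1), applied to $e_1-e_2$ and to $V_1$, gives $\theta(f_1)=-1$ and condition (1) of Definition 3.2.

The element $e_1-e_2\in\mathfrak h$ maps $\mathfrak g_{-1}=\mathfrak s_{-1}$ onto $\mathfrak s_1$. So the complex structure of $W$ preserves $\mathfrak s_{odd}$ and its orthogonal space $V_0$. By (3.3),
$$W^{01}=W^{01}_{\mathfrak s}+V_0^{01}.$$
Integrability gives
$$[W^{01}_{\mathfrak s}\cap\mathfrak s_{-1}^{\mathbb C},\,V_0^{01}]\subset\mathfrak h^{\mathbb C}\cap V_{-1}^{\mathbb C}=0.$$
Applying $\operatorname{ad}e_1$, we obtain $[W^{01}_{\mathfrak s},V_0^{01}]=0$. So $V$ is admissible and $M$ belongs to row 7. ∎

## 7. Case of an elliptic Reeb element

In this section $t_+=\infty$ and $Z$ generates a circle.

### 7.1 The associated standard structure

The curve $e^{\zeta A}\Lambda$ is periodic, so it defines a holomorphic map from a punctured disc to the ball of Lemma 4.1. This map extends over the puncture. By the maximum principle, the value at the puncture lies in the open ball.

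Hence $\mathfrak q_\infty=\lim_{t\to\infty}\mathfrak q_t$ is positive and $A$-invariant. It plays the role of the associated standard structure of [2]. The algebra $\mathfrak p=\mathfrak q_\infty+\mathbb CZ$ makes $B=G/K_0$ a homogeneous Kähler manifold, where $\mathfrak k_0=\mathfrak l+\mathbb RZ$.

**Lemma 7.1.** *Every maximal torus $\mathfrak c$ of $\mathfrak p$ has a weight $\alpha$ on $\mathfrak q_\infty$ and a weight $\beta$ on $\mathfrak g^{\mathbb C}/\mathfrak q_\infty$ such that*
$$\alpha-\beta=-ij\,\theta|_{\mathfrak c}\qquad\text{for some } j>0. \tag{7.1}$$

*Proof.* Grade $\mathfrak g^{\mathbb C}$ by the eigenvalues of $-iA$. Then $\mathfrak q_\infty$ is spanned by the lowest components of the elements of $\mathfrak q$.

Its part of degree zero is the image of the algebraic subalgebra $\mathfrak q\cap\mathfrak g^{\mathbb C}_{\ge0}$. Its other homogeneous parts consist of nilpotent elements. So $\mathfrak q_\infty$ and $\mathfrak p$ are algebraic. By conjugacy of maximal tori we may assume that $Z\in\mathfrak c$.

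The torus $\mathfrak c_0=\mathfrak c\cap\ker\theta$ lifts to a torus of $\mathfrak q\cap\mathfrak g^{\mathbb C}_{\ge0}$. This lift is conjugate to $\mathfrak c_0$ by $\exp\mathfrak g^{\mathbb C}_{>0}$. So some conjugate $\mathfrak q'$ of $\mathfrak q$ contains $\mathfrak c_0$ and has the same limit $\mathfrak q_\infty$.

We have $\mathfrak q'\ne\mathfrak q_\infty$, since $\mathfrak q'$ is its own normalizer. Thus $\mathfrak q'$ is the graph of a non-zero map from $\mathfrak q_\infty$ to a $\mathfrak c$-invariant complement. This map commutes with $\mathfrak c_0$ and raises the degree. Any non-zero homogeneous component of it gives (7.1). ∎

**Lemma 7.2.** *If $\mathfrak n\ne0$, then*
$$\mathfrak g=(\mathfrak k\oplus\mathbb Rx)\ltimes(V+\mathbb Re),$$
*where $\mathfrak k$ is compact and $x$ acts by $1$ on $V$ and by $2$ on $e$.*

*Proof.* **Step 1: the rank is at most two.** By (B), $B=D\times\Phi$, where $D$ is a bounded domain and $\Phi$ is a flag manifold. The group $G$ acts on $D$ with compact stabilizer $K$. So a maximal triangular subgroup $T$ is simply transitive on $D$.

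Let $\mathfrak p_D\supset\mathfrak p$ be the complex isotropy algebra of $D$. It acts on the fiber $\Phi$ through a semisimple quotient. By Borel's fixed point theorem, after conjugating $T$ by $K$ we have $\mathfrak t^{\mathbb C}\cap\mathfrak p_D\subset\mathfrak p$. Then $\mathfrak t$ is a normal $j$-algebra for the form $\omega$.

In the notation of (C), the elements
$$u_i=H_i+ie_i=\operatorname{Ad}\exp\Big(-i\sum_l e_l\Big)H_i$$
are semisimple, commute and lie in $\mathfrak p$. Positivity gives $\theta(e_i)>0$. Apply (7.1) to a maximal torus containing the $u_i$. The left side is real on $u_i$, so
$$(\alpha-\beta)(u_i)=j\,\theta(e_i)>0\qquad\text{for all }i. \tag{7.2}$$

The $u_i$ have the same weights on $\mathfrak g^{\mathbb C}$ as the $H_i$. These are zero, the roots of $\mathfrak t$, and the negatives of those roots which occur in a reductive Levi subalgebra containing the $H_i$. Define the *degree* of $\sum c_i\varepsilon_i$ to be $\sum c_i$.

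By (C), the weights on $\mathfrak g^{\mathbb C}/\mathfrak p_D$ have degree $1$ or $2$, and they exhaust the weights of degree $2$ with their multiplicities. So the weights on $\mathfrak p_D$ have degree at most $1$. A weight on $\mathfrak p_D/\mathfrak p$ is a root of a semisimple quotient of $\mathfrak p_D$, so its degree is at least $-1$.

Hence $\deg(\alpha-\beta)\le2$. By (7.2), either $r=1$, or $r=2$ and, after relabeling, $\alpha=\varepsilon_2$ and $\beta=-\varepsilon_1$.

The ideal $\mathfrak n\subset\mathfrak t$ contains some $e_i$. So $\sum H_i$ has positive trace on $\mathfrak n$, and the semisimple part of $\mathfrak g$ has real rank less than $r$. For $r=1$ this proves the lemma.

**Step 2: the rank is not two.** Suppose that $r=2$. Then $\varepsilon_1$ is a root of a simple factor $\mathfrak s$ of real rank one. By reflection $-2\varepsilon_1$ is a weight, so $2\varepsilon_1$ is also a root of $\mathfrak s$. Hence $\mathfrak s=\mathfrak{su}_{n,1}$. The Levi subalgebra is $\mathfrak s\oplus\mathfrak k'\oplus\mathbb RH_2$, with $\mathfrak k'$ compact.

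The line $\mathbb Re_2$ is an eigenspace of $H_2$, so $\mathfrak s$ annihilates it. Therefore the reflection fixes $\varepsilon_2$. It follows that $\mathfrak n=V+\mathbb Re_2$, where the weights of $V$ are among $\varepsilon_2$ and $\varepsilon_2\pm\varepsilon_1$.

Decomposing under $u_2$ gives
$$\mathfrak p=\mathbb Cu_2+\mathfrak p^0+\mathfrak p^1,\qquad \mathfrak p^0\subset(\mathfrak s+\mathfrak k')^{\mathbb C},\qquad \mathfrak p^1\subset V^{\mathbb C}.$$
The algebra $\mathfrak p^0$ contains a compact Cartan subalgebra of $\mathfrak s+\mathfrak k'$. Apply (7.1) to a maximal torus containing this subalgebra and $u_2$. Evaluating on $u_2$ shows that $\alpha$ is a weight of $\mathfrak p^1$, and that $\beta$ is zero or a root of $\mathfrak s+\mathfrak k'$ not in $\mathfrak p^0$.

Let $\Delta$ be the set of non-compact roots $\gamma$ whose root vector $E_\gamma$ lies in $\mathfrak p^0$. These are the non-compact roots of $\mathfrak p_D$, so $\Delta$ is invariant under the Weyl group of $K$. Normalize $h_\gamma=[E_\gamma,\bar E_\gamma]$ by $\gamma(h_\gamma)=2$, and put
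$$\xi=-\sum_{\gamma\in\Delta}h_\gamma.$$
Compact roots vanish on $\xi$, and the roots of $-\Delta$ are positive on it. So $\beta(\xi)\ge0$.

Each $h_\gamma$ is conjugate to $2H_1$, so its eigenvalues on $V^{\mathbb C}$ are among $0,\pm1$. Suppose that $v\in\mathfrak p^1$ has eigenvalue $-1$. Then $w=[E_\gamma,v]\in\mathfrak p^1$ satisfies $i\omega(w,\bar w)=-i\omega(v,\bar v)$, which contradicts positivity. So $\alpha(\xi)\le0$.

On the other hand, $i\theta(h_\gamma)>0$ by positivity. Thus (7.1) gives $(\alpha-\beta)(\xi)>0$, a contradiction. ∎

### 7.2 Conclusion of the elliptic case

**Proposition 7.3.** *If $t_+=\infty$ and $Z$ is elliptic, then $M$ is of type II or III.*

*Proof.* There is an inner end, and $\mathfrak h,W,N$ now refer to it. If $\mathfrak n=0$, Lemma 4.4 applies. We show that otherwise $M$ is spherical, contrary to our assumption.

Write $\mathfrak g$ as in Lemma 7.2. By Lemma 4.6, $\mathfrak h$ contains a non-zero hyperbolic element. After conjugating the decomposition, we have $x\in\mathfrak h$.

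Since $\theta(\mathfrak n)\ne0$ and $T_ZS=\ker\theta$, the hypersurface $S$ projects onto an open subset of $\mathfrak g/(\mathfrak d+\mathfrak n)$. But $H$ acts on this space through a compact group, so the space is zero. Thus $x$ has no zero eigenvalue on $N$. By (4.2) it has none on $W$. Hence $\mathfrak k+\mathbb Rx\subset\mathfrak h$.

We have $e\notin\mathfrak d$, because $\theta(e)\ne0$. An element of $\mathfrak h\cap V$ acts on $N$ with square zero, so it vanishes by (4.1) and Lemma 4.2. Therefore
$$\mathfrak h=\mathfrak k+\mathbb Rx,\qquad \mathfrak q_{t_-}=\mathfrak h^{\mathbb C}+W^{01},\qquad W^{01}\subset V^{\mathbb C}.$$

So $M$ is locally a $G$-orbit in $X=\exp\mathfrak n^{\mathbb C}/\exp W^{01}$. This space has holomorphic coordinates $(u,w)$ of weights $1$ and $2$ under $x$.

Let $V'$ be a $\mathfrak k$-invariant complement of $W$ in $V$. Every orbit of $\exp\mathfrak n$ in $X$ contains exactly one point $\exp(iy+i\rho e)$, with $y\in V'$ and $\rho\in\mathbb R$. By weights, $y$ is real linear in $u$, and $\rho$ is the sum of $\operatorname{Im}w$ and a real quadratic form in $u$.

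The group $H$ acts on $(y,\rho)$ by $(\lambda ay,\lambda^2\rho)$, with $\lambda>0$ and $a$ orthogonal. The hypersurface $M$ is not contained in the real linear subspace $y=0$, since it is not Levi flat. So it is contained in a quadric $\rho=c|y|^2$. A strictly pseudoconvex quadric of this form is spherical. ∎

## 8. Proof of the main results

*Proof of Theorem 1.1.* The converse assertion is classical for types I and III. For types II and IV it was proved in §3.

Let $M$ be locally homogeneous and strictly pseudoconvex. If $M$ is spherical, or if $Z$ normalizes $\mathfrak q$, then $M$ is of type I. Otherwise there is an end, by Lemma 4.1. If $\mathfrak h$ is not algebraic at some end, $M$ is of type II by Lemma 4.3. In the remaining cases Proposition 4.7 holds, and there are three possibilities.

- There is an outer end which is not Lorentzian. Then $M$ is of type II, by Propositions 6.1 and 5.1.
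- There is a Lorentzian outer end. Then $M$ is of type II, III or IV, by Propositions 6.2 and 6.3.
- There is no outer end. Then $Z$ is nilpotent or elliptic, and $M$ is of type II or III, by Propositions 5.1 and 7.3. ∎

*Proof of Corollary 1.2.* Only row 7 needs comment. In a given dimension there are finitely many values of $n$ and finitely many symplectic modules $V$, up to isomorphism.

The space $V_0$ is the orthogonal sum of $[\mathfrak s_{odd},V_{-1}+V_1]$ and the trivial submodule of $V$. On the first summand, $V_0^{01}$ is forced to be $[W^{01}_{\mathfrak s},V_{-1}+V_1]$. On the second it is unique up to a symplectic transformation. ∎
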